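\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\bT}{\mathbf T}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\sh}{\mathsf h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Eis}{Eis}

\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
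\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\begin{document}

\title{Non-vanishing for triple products and toric periods of a Maass form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix Hecke--Maass cusp forms $\varphi$ and $\psi$ for $\SL_2(\Z)$. Assuming the Generalized Riemann Hypothesis, we prove that $L(\frac12,\varphi\times\psi\times u)\neq0$ for a positive proportion of the Hecke--Maass cusp forms $u$. In particular, a positive proportion of the coefficients in the spectral expansion of $\varphi^2$ are non-zero. We prove the same for the twists of $\varphi$ by unramified Hecke characters of a fixed quadratic field, which govern the Fourier coefficients of $\varphi$ along closed geodesics and around CM points. The proportion is an absolute constant, and it is attained in short intervals of the spectrum. No second moment is known in either family. We use a twisted first moment, the positivity of the central values, and a mollifier built from truncated exponentials.
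\end{abstract}

\maketitle

\section{Introduction}

In a family of automorphic $L$-functions with root number $+1$, one expects almost all central values to be non-zero. There are two classical ways to obtain a positive proportion. One is to evaluate the first two mollified moments, as Iwaniec and Sarnak \cite{IS} did for holomorphic cusp forms, and Balkanova, Huang, and S\"odergren \cite{BHS} for Maass forms. The other is to compute the one-level density of low-lying zeros under the Generalized Riemann Hypothesis (GRH), as in the work of Iwaniec, Luo, and Sarnak \cite{ILS}. Both require the family to be large compared to the conductor.

We study two families which are too small for either method. They arise from expanding a single Hecke--Maass cusp form $\varphi$ for $\SL_2(\Z)$. The first comes from the triple products $\langle\varphi^2,u\rangle$, or more generally $\langle \varphi\psi,u\rangle$, where $u$ runs over the Hecke--Maass cusp forms, of Laplace eigenvalue $\frac14+t_u^2$. Their decay was studied by Sarnak \cite{Sar} and by Bernstein and Reznikov \cite{BR99}, and their squares were related to the values $L(\frac12,\varphi\times\psi\times u)$ by Watson \cite{Wat} and Ichino \cite{Ich}. Bernstein and Reznikov \cite{BR10} proved a subconvex bound for these values, and Blomer, Jana, and Nelson \cite{BJN} reached the Weyl exponent. Less is known about non-vanishing. Reznikov \cite{Rez01} showed that infinitely many triple products are non-zero. Blomer, Li, and Miller \cite{BLM} proved that $L(\frac12,\Pi\times u)\ne0$ infinitely often for every self-dual cusp form $\Pi$ of level one on $\GL_4$. An asymptotic formula for the first moment is indicated in \cite[Section 1.2]{BJN}. Together with the Lindel\"of hypothesis, such a formula gives $T^{2-\varepsilon}$ non-zero values among the $\asymp T^2$ forms with $t_u\le T$.

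The second family comes from the Fourier coefficients of $\varphi$ along a fixed closed geodesic, or along the circles centered at a fixed CM point. By Waldspurger's formula \cite{Wal}, they are governed by the values $L(\frac12,\varphi\times\theta_\chi)$, where $\theta_\chi$ is the theta series of a Hecke character $\chi$ of a fixed quadratic field. Here too the emphasis has been on upper bounds; see \cite{Rez08,Ven,BBKT}. In the related setting of class group characters of a varying imaginary quadratic field, Michel and Venkatesh \cite{MV07} showed that the number of non-zero values is at least a small power of the discriminant.

In both of our families the conductor is the fourth power of the number of $L$-functions, and an asymptotic formula for the second moment is far out of reach. As far as we know, a positive proportion of non-vanishing was not known in either of them, even under GRH. We prove it in this paper. The Ramanujan conjecture is not assumed.

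\begin{thm}\label{thm-triple}
Assume GRH. There are absolute constants $c,\delta>0$ with the following property. Let $\varphi,\psi$ be Hecke--Maass cusp forms for $\SL_2(\Z)$, not necessarily distinct. If $T$ is large enough in terms of $\varphi$ and $\psi$, and $T^{1-\delta}\le H\le T/2$, then
$$\#\{u : |t_u-T|\le H,\ L(\tfrac12,\varphi\times\psi\times u)\ne0\}\ \ge\ c\,\#\{u: |t_u-T|\le H\}.$$
\end{thm}

For a quadratic field $K$, let
$$\cT=K^\times\backslash \A_K^\times/\A^\times\widehat{\cO}_K^\times .$$
This is a compact abelian Lie group of dimension one. Its characters are the Hecke characters of $K$ which are trivial on $\A^\times$ and unramified at the finite places. Define $\tau(r)\in (K\otimes\R)^\times$ to be $e^{ir}$ if $K$ is imaginary and $(e^{r/2},e^{-r/2})$ if $K$ is real. The frequency $t_\chi\in\R$ of a character $\chi$ is defined by $\chi(\tau(r))=e^{it_\chi r}$.

\begin{thm}\label{thm-toric}
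Assume GRH. There are absolute constants $c,\delta>0$ with the following property. Let $\varphi$ be a Hecke--Maass cusp form for $\SL_2(\Z)$ and let $K$ be a quadratic field. If $T$ is large enough in terms of $\varphi$ and $K$, and $T^{1-\delta}\le H\le T/2$, then
$$\#\{\chi\in\widehat\cT : |t_\chi-T|\le H,\ L(\tfrac12,\varphi\times\theta_\chi)\ne0\}\ \ge\ c\,\#\{\chi\in\widehat\cT: |t_\chi-T|\le H\}.$$
\end{thm}

In terms of periods, we obtain the following.

\begin{cor}\label{cor-periods}
Assume GRH, and let $\varphi$ be a Hecke--Maass cusp form for $\SL_2(\Z)$.
\begin{enumerate}
\item[(a)] We have $\langle\varphi^2,u\rangle\neq0$ for $\gg T^2$ of the forms $u$ with $t_u\le T$, as $T\to\infty$.
\item[(b)] Let $\gamma:\R/\ell\Z\to\SL_2(\Z)\backslash\mathbb H$ be the closed geodesic attached to a real quadratic field of narrow class number one, parametrized by arc length. The integers $n\geq 1$ such that $\int_0^\ell\varphi(\gamma(r))e^{-2\pi inr/\ell}\,dr\ne0$ have positive lower density.
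\item[(c)] Write $\varphi=\sum_n\varphi_n(\varrho)e^{in\vartheta}$ in geodesic polar coordinates around the CM point attached to an imaginary quadratic field of class number one. The integers $n\ge1$ such that $\varphi_n\not\equiv0$ have positive lower density.
\end{enumerate}
\end{cor}

GRH enters mainly through Soundararajan's bound \cite{Sound} for the logarithm of a central value in terms of a short sum over primes. We split this sum into ranges as Harper \cite{Harper} does, and we use the products of truncated exponentials of Radziwi\l\l{} and Soundararajan \cite{RS}. Mollifiers of this shape were used by Lester and Radziwi\l\l{} \cite{LR} for quadratic twists. David, Florea, and Lal\'in \cite{DFL} used them to obtain a positive proportion of non-vanishing for cubic $L$-functions over function fields, with an upper bound for the second mollified moment in place of an asymptotic formula. Those papers rely on orthogonality relations in the family. We use instead that our central values are non-negative. This allows us to discard the members on which the mollifier behaves badly by means of the first moment alone, and on the remaining members the mollified value is bounded pointwise. The constant $c$ is very small, and we have not tried to compute it.

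\subsection{Statement of the results}

We treat the two families together. In case (A), $\cF$ is the set of Hecke--Maass cusp forms $\sigma=u$ for $\SL_2(\Z)$ up to scaling, and we put $x_p(\sigma)=\lambda_u(p)$ and
$$L(s,\sigma)=L(s,\varphi\times\psi\times u),\qquad D(s,\sigma)=L(s,\sym^2\varphi)L(s,\sym^2\psi)L(s,\sym^2u).$$
In case (B), $\cF$ is the set of characters $\sigma=\chi$ of $\cT$, and we put $x_p(\sigma)=\sum_{N\fp=p}\chi(\fp)$ and
$$L(s,\sigma)=L(s,\varphi\times\theta_\chi),\qquad D(s,\sigma)=L(s,\sym^2\varphi)L(s,\chi_K),$$
where $\chi_K$ is the quadratic character of $K$. All $L$-functions are taken without their gamma factors. By GRH we mean the Riemann hypothesis for the functions $L(s,\sigma)$ and $D(s,\sigma)$, and in case (A) also for $L(s,\varphi\times\psi)$. We write
$$\cL(\sigma)=\frac{L(\frac12,\sigma)}{D(1,\sigma)},\qquad N(T)=\#\{\sigma\in\cF: 0<t_\sigma\le T\}.$$

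In case (A), let $\cF^*\supset\cF$ be the whole spectrum of $L^2(\PGL_2(\Z)\backslash\PGL_2(\R))$. It also contains the constants, the holomorphic cusp forms, and the unitary Eisenstein series, and $x_p$ still denotes the eigenvalue of the $p$th Hecke operator. In case (B), let $\cF^*=\cF$. Each $x_p$ is a bounded real function on $\cF^*$. In Section \ref{sec-model} we define independent random variables $X_p$ which model the $x_p$ when the family is weighted by $\cL$. For $n=\prod p^{k_p}$ we write $x^n=\prod x_p^{k_p}$ and $X^n=\prod X_p^{k_p}$.

From now on $T$ is large in terms of the \emph{fixed data}, namely $(\varphi,\psi)$ in case (A) and $(\varphi,K)$ in case (B). Implied constants are absolute, except that those in $O_*$ and $\ll_*$ may depend on the fixed data.

Our first result is a twisted first moment. The measure $\nu$ in it is given by squares of periods, and $z$ measures the distance to $T$ in units of $\eta T$.

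\begin{thm}\label{thm-moment}
There are absolute constants $\delta_0>0$ and $C_0\ge1$ with the following property. For $T^{-\delta_0}\le\eta\le1$, there are a finite measure $\nu$ on $\cF^*$, a real measurable function $z$ on $\cF^*$, and numbers $m_0=1$ and $m_2\in[0,C_0]$, such that:
\begin{enumerate}
\item[(i)] for $k\in\{0,2\}$ and all $n\ge1$,
$$\Big|\int z^kx^n\,d\nu-m_k\,\E X^n\Big|\le n^2T^{-\delta_0};$$
\item[(ii)] for $\sigma\in\cF$, we have $|t_\sigma-T|\le2\eta T|z(\sigma)|$ and
$$\nu(\{\sigma\})\le \frac{C_0\,\cL(\sigma)}{\eta N(T)};$$
\item[(iii)] under GRH, the set of $\sigma\in\cF^*\setminus\cF$ with $\eta|z(\sigma)|\le\frac12$ has measure at most $T^{-\delta_0}$.
\end{enumerate}
\end{thm}

Our second result provides the mollifier. Its proof uses no property of $\nu$ other than (i).

\begin{thm}\label{thm-mollifier}
Assume GRH. There are absolute constants $\kappa\ge1$ and $c_0>0$ with the following property. For $\nu$ and $z$ as in Theorem \ref{thm-moment}, there is a measurable function
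$$M:\cF^*\to\big[0,\exp((\log\log T)^3)\big]$$
which vanishes where $|z|>\kappa$, and which satisfies
$$\int M\,d\nu\ge c_0,\qquad\qquad \cL(\sigma)M(\sigma)\le1\quad\text{for $\sigma\in\cF$ with } T/2\le t_\sigma\le2T.$$
\end{thm}

\subsection{Proof of Theorems \ref{thm-triple} and \ref{thm-toric}}\label{sec-deduction}

Take $\delta=\delta_0/2$ and $\eta=H/(2\kappa T)$. Where $M\neq0$ we have $\eta|z|\le\frac14$, so by (iii) the set $\cF^*\setminus\cF$ contributes $o(1)$ to $\int M\,d\nu$. By (ii), every $\sigma\in\cF$ with $M(\sigma)\ne0$ satisfies $|t_\sigma-T|\le H$. Hence
$$\frac{c_0}2\le\frac{C_0}{\eta N(T)}\sum_{|t_\sigma-T|\le H}\cL(\sigma)M(\sigma)\le\frac{2\kappa C_0T}{HN(T)}\,\#\{\sigma\in\cF:|t_\sigma-T|\le H,\ \cL(\sigma)\ne0\}.$$
By \eqref{weyl} below, the total number of $\sigma\in\cF$ with $|t_\sigma-T|\le H$ is $\ll HN(T)/T$. \qed

\subsection{Overview of the paper}

Section \ref{sec-background} collects the facts we quote, including the period formulas, and defines the random model. In Section \ref{sec-upper} we bound $\cL(\sigma)$ by a short Euler product, and we check that the reciprocal of this product has expectation $\asymp1$ in the model. Theorem \ref{thm-mollifier} is proved in Section \ref{sec-mollifier}. Theorem \ref{thm-moment} is proved in Section \ref{sec-moment}, using Parseval's identity and the mixing of the geodesic flow. That section ends with the proof of Corollary \ref{cor-periods}.

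\section{Background}\label{sec-background}

Every Maass cusp form for $\SL_2(\Z)$ has a real spectral parameter, which we take to be positive. In case (B), the group $\cT$ is a finite union of orbits of $\tau(\R)$. Let $\mathcal V$ be its total length in the parameter $r$. By Weyl's law \cite[Chapter 11]{Iw} in case (A), and by duality in case (B),
\begin{equation}\label{weyl}
N(T)=\frac{T^2}{12}+O(T\log T)\quad\text{and}\quad N(T)=\frac{\mathcal VT}{2\pi}+O_*(1),\quad\text{respectively.}
\end{equation}

For $t_\sigma>0$, the functions $L(s,\sigma)$ and $D(s,\sigma)$ are products of entire standard and Rankin--Selberg $L$-functions, by Gelbart and Jacquet \cite{GJ} and Ramakrishnan \cite{Ram}. The shifts in their gamma factors have non-negative real part, and their analytic conductors are $\ll_*(1+t_\sigma)^8$.

Write $\lambda_\varphi(p)=\alpha_\varphi(p)+\alpha_\varphi(p)^{-1}$ with $|\alpha_\varphi(p)|\ge1$. Kim and Sarnak \cite{KSa} proved that
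\begin{equation}\label{KS}
|\alpha_\varphi(p)|\le p^{7/64}
\end{equation}
for every Hecke--Maass cusp form. In case (B) we set $\psi=\varphi$. In both cases we define
$$r_p=\frac{(1+\lambda_\varphi(p)^2)(1+\lambda_\psi(p)^2)}p\ll p^{-9/16}.$$
The lifts $\Pi=\sym^2\varphi$ and $\Pi=\sym^3\varphi$ are automorphic \cite{GJ,KSh}. The Dirichlet series $-\frac{L'}{L}(s,\Pi\times\Pi)$ has non-negative coefficients and converges for $s>1$. For the cuspidal representation $\sym^2\varphi$ it equals $(s-1)^{-1}+O_*(1)$ near $s=1$, and we may take $s=1+1/\log y$. The same holds for $\psi$. It follows that
\begin{equation}\label{primesums}
\sum_{p\le y}r_p\log p\ll\log y\quad(y\ge y_0),\qquad\qquad\sum_p\frac{\lambda_\varphi(p)^6+\lambda_\psi(p)^6}{p^s}<\infty\quad(s>1),
\end{equation}
where $y_0$ depends on the fixed data. In particular $\sum_pr_p^{3/2}$ converges.

\subsection{Representations}

Let $G=\PGL_2(\R)$ and $\cX=\PGL_2(\Z)\backslash G$. Let $\cX_n=\Gamma_0(n)\backslash\PSL_2(\R)$, so that $\cX_1=\cX$. These spaces and $\cT$ carry their invariant probability measures. We put
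$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}=e^{x\se},\quad n'(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}=e^{x\sff},\quad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad \sh=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
In any representation of $G$ we have
\begin{equation}\label{conj}
\se\, a(Q)=Q^{-1}a(Q)\,\se,\qquad \sff\, a(Q)=Q\,a(Q)\,\sff,\qquad \sh\,a(Q)=a(Q)\,\sh.
\end{equation}
The Casimir operator $\cC=-\frac14\sh^2-\frac12(\se\sff+\sff\se)$ acts by $\frac14+t^2$ on a principal series with parameter $t$. It acts by a non-positive scalar on the constants and on the discrete series. The Sobolev norm $S_d(v)$ is the sum of $\|\mathsf Dv\|$ over the monomials $\mathsf D$ of degree at most $d$ in $\se,\sff,\sh$.

Let $\pi_\varphi\subset L^2(\cX)$ be the space of smooth vectors in the representation generated by $\varphi$. As $\varphi$ is cuspidal, there is an absolute $d$ such that (see \cite[Section 2.4]{MV})
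\begin{equation}\label{sup}
\|v\|_\infty\ll_*S_d(v)\qquad(v\in\pi_\varphi).
\end{equation}
We identify $\pi_\varphi$ isometrically with each of the following two models.

The \emph{induced model} consists of the smooth functions $f$ on $G$ such that
$$f(n(x)a(y)g)=\sgn(y)^{\epsilon_\varphi}|y|^{1/2+it_\varphi}f(g),$$
where $\epsilon_\varphi\in\{0,1\}$ is the parity of $\varphi$. We write $f[x]=f(n'(x))$, and then $\|f\|^2=\int|f[x]|^2dx$. Every function in $C_c^\infty(\R)$ occurs as $f[\cdot]$. The Lie algebra acts by first order differential operators with polynomial coefficients, $\sff$ acts by $d/dx$, and $(a(Q)f)[x]=Q^{1/2+it_\varphi}f[Qx]$ for $Q>0$.

The \emph{Whittaker model} consists of functions $W$ on $G$ with $W(n(x)g)=e^{ix}W(g)$. We write $W(y)=W(a(y))$, and then $\|W\|^2=\int_{\R^\times}|W(y)|^2d^\times y$. Every function in $C_c^\infty(\R^\times)$ occurs in this way. Here $\se$ acts by $iy$ and $\sh$ acts by $2y\,d/dy$. Since $\cC$ is a scalar, $\sff$ acts by a second order differential operator with smooth coefficients on $\R^\times$.

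Selberg's bound $\frac3{16}$ gives mixing uniformly in the level (see \cite[Section 9.1]{Ven}). Namely, there is an absolute $d$ such that for $Q\ge1$, all $n$, and all smooth vectors $\Phi_1,\Phi_2\in L^2(\cX_n)$,
\begin{equation}\label{mixing}
\int_{\cX_n}\Phi_1(g)\Phi_2(ga(Q))\,dg=\int_{\cX_n}\Phi_1\int_{\cX_n}\Phi_2+O\big(Q^{-1/5}S_d(\Phi_1)S_d(\Phi_2)\big).
\end{equation}

\subsection{Hecke operators and the random model}\label{sec-model}

For $F\in L^2(\cX)$, let $A_nF(g)$ be the average of $F(a(n)\gamma g)$ over $\gamma\in\Gamma_0(n)\backslash\SL_2(\Z)$. The operators $A_n$ are self-adjoint, commute with $G$, and are multiplicative in $n$. The $p$th Hecke operator is $(p+1)p^{-1/2}A_p$, and
\begin{equation}\label{hecke}
(p+1)A_pA_{p^k}=pA_{p^{k+1}}+A_{p^{k-1}}\qquad(k\ge1).
\end{equation}
Thus $A_n$ acts on each constituent of $L^2(\cX)$ by a fixed polynomial $\Omega_n$ in the Hecke eigenvalues at the primes dividing $n$. Let $\omega_\varphi(n)$ be its eigenvalue on $\pi_\varphi$. We have
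\begin{equation}\label{omega}
(p+1)\,\omega_\varphi(p)=\sqrt p\,\lambda_\varphi(p),\qquad(p+1)\,\omega_\varphi(p^2)=\lambda_\varphi(p)^2-1-\frac1p.
\end{equation}

In case (A), let $\mu_p$ be the $p$-adic Plancherel measure on $[-2,2]$. The polynomials $\Omega_{p^k}$ are orthogonal for $\mu_p$, with squared norms $[\SL_2(\Z):\Gamma_0(p^k)]^{-1}$. Let $J_p$ be the interval $|x|\le p^{7/64}+p^{-7/64}$. In case (B), let $\mu_p$ be the law of $2\cos\vartheta$ with $\vartheta$ uniform if $p$ splits, the uniform measure on $\{\pm1\}$ if $p$ ramifies, and the point mass at $0$ if $p$ is inert. Let $J_p$ be the support of $\mu_p$. In both cases $x_p(\sigma)\in J_p$ for $\sigma\in\cF$.

The Euler factors $L_p(s,\sigma)$ and $D_p(s,\sigma)$ depend on $\sigma$ only through $x=x_p(\sigma)$. We define
$$\rho_p(x)=\zeta_p(2)^{j}\,\frac{L_p(\frac12,\sigma)}{D_p(1,\sigma)},$$
with $j=2$ in case (A) and $j=1$ in case (B). By \eqref{KS}, $\rho_p$ is the exponential of a real series which converges uniformly on $J_p$, so it is continuous and positive there. The unramified computations of Ichino \cite[Lemma 2.2]{Ich} and Waldspurger \cite{Wal} (see also \cite[Theorem 1.2]{II}) express $\rho_p$ as an integral of spherical matrix coefficients. In case (A) they state that
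$$\rho_p(x)=\sum_{k\ge0}[\SL_2(\Z):\Gamma_0(p^k)]\,\omega_\varphi(p^k)\omega_\psi(p^k)\Omega_{p^k}(x).$$
In case (B) they state that $\rho_p(2\cos\vartheta)=\sum_{k\in\Z}\omega_\varphi(p^{|k|})e^{ik\vartheta}$ for split $p$, and that $\rho_p(0)=1$ for inert $p$. For ramified $p$, one checks directly that $\rho_p(\pm1)=1\pm\omega_\varphi(p)$.

Hence $\rho_p\mu_p$ is a probability measure. We let the $X_p$ be independent random variables with these laws. In case (A) we then have
\begin{equation}\label{modelA}
\E\,\Omega_n(X)=\omega_\varphi(n)\omega_\psi(n).
\end{equation}
In case (B) we can write $X_p=\sum_{N\fp=p}\xi(\fp)$, where $\xi$ is a random unitary character of the group of ideals of $K$, trivial on rational ideals, such that
\begin{equation}\label{modelB}
\E\,\xi(\fa)=\omega_\varphi(N\fa)\qquad\text{for primitive }\fa.
\end{equation}
Here an integral ideal is called primitive if no rational prime divides it.

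\subsection{Period formulas}

Let $W\in\pi_\varphi$ be in the Whittaker model and let $f\in\pi_\psi$ be in the induced model. Let $v$ be a smooth vector in a tempered principal series, with Whittaker function $W_v$. The integral
\begin{equation}\label{ell}
I(W\otimes f,v)=\int_\R\int_{\R^\times}W(a(y)n'(x))\,f(a(y)n'(x))\,\overline{W_v(a(y)n'(x))}\,\frac{d^\times y}{|y|}\,dx
\end{equation}
converges absolutely and is continuous in $W$ and $f$ for the Sobolev norms. The next statement is Ichino's formula \cite[Theorem 1.1]{Ich}, with its Rankin--Selberg analogue for Eisenstein series \cite[Section 4.4]{MV}. We have used \cite[Lemma 3.4.2]{MV} to replace the archimedean integral of matrix coefficients by a constant multiple of $|I|^2$.

\begin{prop}\label{ichino}
Let $v_1\in\pi_\varphi$ and $v_2\in\pi_\psi$. For a Hecke--Maass cusp form $u$ and $v\in\pi_u$,
$$\langle v_1v_2,v\rangle=c_u\,I(v_1\otimes v_2,v),\qquad |c_u|^2=C_1\cL(u),$$
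where $C_1>0$ is absolute. If $\Eis(v)$ is the unitary Eisenstein series attached to a vector $v$ in the induced representation with parameter $t>0$, then
$$\langle v_1v_2,\Eis(v)\rangle=c_t\,I(v_1\otimes v_2,v),\qquad |c_t|\ll_*\Big|\frac{L(\frac12+it,\varphi\times\psi)}{\zeta(1+2it)}\Big|.$$
The numbers $c_u$ and $c_t$ do not depend on the vectors.
\end{prop}

With this normalization, the Plancherel measure on the continuous spectrum is a constant multiple of $dt$.

In case (B), we embed $K$ in $M_2(\Q)$ through its action on a basis of $\cO_K$. This embeds the torus $\bT=K^\times/\Q^\times$ in $\PGL_2$, and it maps $\widehat\cO_K^\times$ into $\PGL_2(\widehat\Z)$. Since $\cX=\PGL_2(\Q)\backslash\PGL_2(\A)/\PGL_2(\widehat\Z)$, every function on $\cX$ restricts to $\cT$. We give $\bT(\R)$ the Haar measure which is $dr$ on $\tau(\R)$. Waldspurger's formula \cite[Proposition 7]{Wal} (see also \cite{II} for the normalization) takes the following form.

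\begin{prop}\label{waldspurger}
There is an absolute constant $C_2>0$ such that, for $v\in\pi_\varphi$ and $\chi\in\widehat\cT$,
$$\Big|\int_\cT v(t)\overline{\chi(t)}\,dt\Big|^2=C_2\,\frac{\cL(\chi)}{\mathcal V}\int_{\bT(\R)}\langle tv,v\rangle\overline{\chi(t)}\,dt.$$
\end{prop}

The group $\bT(\R)$ acts simply transitively on the complement of at most two irrational points of the projective line. Restricting the induced model to $\bT(\R)$ and rescaling therefore gives an equivariant isometry $v\mapsto\widetilde v$ from $\pi_\varphi$ into $L^2(\bT(\R))$. It follows that
\begin{equation}\label{localtoric}
\int_{\bT(\R)}\langle tv,v\rangle\overline{\chi(t)}\,dt=\Big|\int_{\bT(\R)}\widetilde v(t)\overline{\chi(t)}\,dt\Big|^2.
\end{equation}
In particular, $\cL(\sigma)\ge0$ in both cases.

\section{Upper bounds for the central values}\label{sec-upper}

Throughout this section and the next we assume GRH. Write
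$$\log L(s,\sigma)=\sum_{p,\,k\geq1}\frac{a_{p,k}}{kp^{ks}},\qquad\log D(s,\sigma)=\sum_{p,\,k\geq 1}\frac{b_{p,k}}{kp^{ks}}.$$
The coefficients are real polynomials in $x=x_p(\sigma)$. We abbreviate $\lambda_\varphi(p)$ and $\lambda_\psi(p)$ to $\lambda_\varphi$ and $\lambda_\psi$. In case (A),
$$a_{p,1}=\lambda_\varphi\lambda_\psi x,\qquad a_{p,2}=(\lambda_\varphi^2-2)(\lambda_\psi^2-2)(x^2-2),\qquad b_{p,1}=x^2+\lambda_\varphi^2+\lambda_\psi^2-3.$$
In case (B), for $p$ unramified in $K$,
$$a_{p,1}=\lambda_\varphi x,\qquad a_{p,2}=(\lambda_\varphi^2-2)(x^2-2\chi_K(p)),\qquad b_{p,1}=\lambda_\varphi^2-1+\chi_K(p).$$

Let $P=T^\theta$, where $\theta\in(0,1)$ is an absolute constant to be chosen in Section \ref{sec-averages}. The implied constants in Lemmas \ref{lem-upper} and \ref{lem-model} do not depend on $\theta$. For $n\le P$ put
$$V(n)=n^{-1/\log P}\Big(1-\frac{\log n}{\log P}\Big),\qquad U(n)=1-\frac nP,$$
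and let both weights vanish for $n>P$. They take values in $[0,1]$, and both are equal to $1+O(\log n/\log P)$ for $n\geq2$. We define
$$Y_p(x)=\frac{a_{p,1}V(p)}{\sqrt p}+\frac{a_{p,2}V(p^2)}{2p}-\frac{b_{p,1}U(p)}p.$$
This is a polynomial of degree at most $2$, whose coefficients are $O(1)$.

We fix a number $p_0\ge y_0$ which is large in terms of the fixed data. In case (B) we take it larger than all the ramified primes.

\begin{lem}\label{lem-upper}
There is an absolute constant $C_3$ such that, for $\sigma\in\cF$ with $T/2\le t_\sigma\le2T$,
$$\cL(\sigma)\le e^{C_3/\theta}\prod_{p\le p_0}\rho_p(x_p(\sigma))\,\exp\Big(\sum_{p_0<p\le P}Y_p(x_p(\sigma))\Big).$$
\end{lem}

\begin{proof}
We may assume that $L(\frac12,\sigma)\ne0$. Chandee's form \cite[Theorem 2.1]{Cha} of Soundararajan's inequality, with $\lambda=1$, states that
$$\log|L(\tfrac12,\sigma)|\le\sum_{p,k}\frac{a_{p,k}V(p^k)}{kp^{k/2}}+\frac{\log \mathfrak q}{\log P}+O(1),$$
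where $\mathfrak q\le T^9$ is the analytic conductor. For the denominator, we have
$$\sum_{p,k}\frac{b_{p,k}U(p^k)}{kp^k}=\frac1{2\pi i}\int_{(1)}\log D(1+s,\sigma)\frac{P^s\,ds}{s(s+1)}=\log D(1,\sigma)+O(P^{-1/4}\log T).$$
Here we moved the line of integration to $\Re s=-\frac14$. To the right of this line, GRH and the Borel--Carath\'eodory theorem give $\log D(1+s,\sigma)\ll\log(T+|s|)$.

By \eqref{KS}, we have $b_{p,k}p^{-k}\ll p^{-25k/32}$. For $k\ge3$ we also have
$$\frac{a_{p,k}}{p^{k/2}}\ll\big(|\alpha_\varphi(p)|^{2k}+|\alpha_\psi(p)|^{2k}\big)p^{-25k/64}\ll(1+\lambda_\varphi^6+\lambda_\psi^6)\,p^{-(11k+42)/64}.$$
Since $11k+42\ge75$, the second part of \eqref{primesums} applies. If $p_0$ is large enough, the terms $a_{p,k}$ with $k\ge3$ and $b_{p,k}$ with $k\ge2$ therefore contribute at most $1$ in total for $p>p_0$. The other terms with $p>p_0$ make up $\sum Y_p$.

For each $p\le p_0$, the difference of the two sums over $k$ tends to
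$$\log\frac{L_p(\frac12,\sigma)}{D_p(1,\sigma)}\le\log\rho_p(x_p(\sigma))$$
as $T\to\infty$. The convergence is uniform in $\sigma$, by the same bounds. This proves the lemma.
\end{proof}

\begin{lem}\label{lem-model}
For $p_0<p\le P$ we have $Y_p(X_p)\ll r_p^{1/2}$ and $\E\,Y_p(X_p)\ll r_p$. Moreover,
$$\prod_{p_0<p\le P}\E\,e^{-Y_p(X_p)}\asymp1.$$
\end{lem}

\begin{proof}
Since $|X_p|\le2$, the first term of $Y_p(X_p)$ is $O(r_p^{1/2})$ and the other two are $O(r_p)$. Therefore
\begin{equation}\label{taylor}
\E\,e^{-Y_p(X_p)}=1+\frac1p\Big(-V(p)q_1+\frac{V(p)^2q_2}2-\frac{V(p^2)q_3}2+U(p)q_4\Big)+O(r_p^{3/2}),
\end{equation}
where $q_1=\sqrt p\,\E a_{p,1}$, $q_2=\E a_{p,1}^2$, $q_3=\E a_{p,2}$, and $q_4=\E b_{p,1}$.

By \eqref{hecke}--\eqref{modelB}, in case (A) we have $\E X_p=\lambda_\varphi\lambda_\psi\sqrt p/(p+1)$ and $\E X_p^2=1+O(r_p)$. For split $p$ in case (B), we have $\E X_p=2\lambda_\varphi\sqrt p/(p+1)$ and $\E X_p^2=2+O(r_p)$. Up to errors $O(pr_p^2)$, this gives the following values.
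$$\begin{array}{l|cccc}
&q_1&q_2&q_3&q_4\\\hline
\text{(A)}&\lambda_\varphi^2\lambda_\psi^2&\lambda_\varphi^2\lambda_\psi^2&-(\lambda_\varphi^2-2)(\lambda_\psi^2-2)&\lambda_\varphi^2+\lambda_\psi^2-2\\
\text{(B), $p$ split}&2\lambda_\varphi^2&2\lambda_\varphi^2&0&\lambda_\varphi^2\\
\text{(B), $p$ inert}&0&0&2(\lambda_\varphi^2-2)&\lambda_\varphi^2-2
\end{array}$$
All entries are $O(pr_p)$, so $\E\,Y_p(X_p)\ll r_p$. In each row, $-q_1+\frac12q_2-\frac12q_3+q_4=0$. Replacing the weights in \eqref{taylor} by $1$, we obtain
$$\log\E\,e^{-Y_p(X_p)}\ll r_p\frac{\log p}{\log P}+r_p^{3/2}.$$
By \eqref{primesums}, the sum of the right-hand side over $p_0<p\le P$ is $O(1)$ when $p_0$ is large enough.
\end{proof}

\section{Setting and proof of Theorem \ref{thm-mollifier}}\label{sec-mollifier}

\subsection{Setting}

Let $P_j=P^{2^{1-j}}$ for $j\ge1$, and let $J\ll\log\log T$ be the largest index with $P_J>p_0$. For $1\le j\le J$, let $I_j$ be the set of primes $p>p_0$ with $P_{j+1}<p\le P_j$, and put
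$$Z_j=-\sum_{p\in I_j}Y_p(x_p).$$
We view $Z_j$ as a polynomial in the variables $x_p$. Under an expectation sign, such polynomials are evaluated at $x_p=X_p$. The $Z_j$ are then independent.

By \eqref{primesums} we have $\sum_{p\in I_j}r_p\ll1$, and by Lemma \ref{lem-model} we have $\E\,e^{\pm3Y_p(X_p)}=1+O(r_p)$. Hence there is an absolute constant $B\ge1$, independent of $\theta$, such that
\begin{equation}\label{B}
\E\,e^{3|Z_j|}\le B,\qquad\qquad\E\,e^{Z_j}\ge\big(\E\,e^{-Z_j}\big)^{-1}\ge B^{-1}.
\end{equation}

For even $\ell$, the polynomial $E_\ell(w)=\sum_{i\le\ell}w^i/i!$ is positive on $\R$ (see \cite[Lemma 1]{RS}). Taylor's formula gives
\begin{equation}\label{trunc}
|E_\ell(w)-e^w|\le\frac{e^{|w|}|w|^{\ell+1}}{(\ell+1)!}\le2^{-\ell}e^{3|w|}.
\end{equation}
In particular,
\begin{equation}\label{trunc2}
E_\ell(w)\le(1+e^{-\ell/4})\,e^w\qquad\text{for }|w|\le\ell/10.
\end{equation}
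We take $\ell_j=2hj$, where $h$ is an absolute integer so large that
\begin{equation}\label{h}
\prod_{j\ge1}(1+e^{-\ell_j/4})\le2,\qquad B^2\sum_{j\ge1}2^{-\ell_j}\le\frac12,\qquad200B^2\sum_{j\ge1}\ell_j^{-2}\le\frac14.
\end{equation}
We also take $\kappa=2\sqrt{C_0}$.

\subsection{The mollifier}

We begin with the small primes. We approximate $\prod_{p\le p_0}\rho_p^{-1/2}$ uniformly by a real polynomial and square it. This gives a polynomial $R$ in the $x_p$ with $p\le p_0$, independent of $T$, such that $\frac12\le R\prod_{p\le p_0}\rho_p\le1$ on $\prod_{p\le p_0}J_p$. We will only use that
\begin{equation}\label{R}
R\ge0\ \text{ on }\cF^*,\qquad R\prod_{p\le p_0}\rho_p(x_p)\le1\ \text{ on }\cF,\qquad\E R\ge\frac14.
\end{equation}
The last inequality holds because $X_p$ has law $\rho_p\mu_p$. Now define
$$\cP=R\prod_{j=1}^JE_{\ell_j}(Z_j)\cdot\bigg(1-\frac{z^2}{\kappa^2}-\sum_{j=1}^J\Big(\frac{10Z_j}{\ell_j}\Big)^2\bigg),\qquad M=\tfrac12e^{-C_3/\theta}\max(\cP,0).$$
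The last factor of $\cP$ is negative as soon as $z$ or one of the $Z_j$ is too large. Since $\nu$ is a positive measure, removing those members of $\cF^*$ can only increase the integral.

\subsection{Averages over the family}\label{sec-averages}

\begin{lem}\label{lem-average}
If $\theta=\delta_0/(112h+26)$, then $\int\cP\,d\nu\gg1$.
\end{lem}

\begin{proof}
Write $\cP=\cP_0-z^2\cP_2$, where $\cP_0$ and $\cP_2$ are polynomials in the $x_p$. On such polynomials we use the norm $\|\sum c_nx^n\|=\sum|c_n|n^2$, which is submultiplicative. We have $\|Y_p\|\ll p^4$. Since $P_j>p_0$ is large, it follows that $\|Z_j\|\le P_j^6$ and $\|E_{\ell_j}(Z_j)\|\le P_j^{7\ell_j}$. As $\sum_j\ell_j2^{1-j}\le8h$, we get
$$\|\cP_0\|+\|\cP_2\|\ll_*P^{56h+13}=T^{\delta_0/2}.$$
Theorem \ref{thm-moment}(i) now gives
$$\int\cP\,d\nu=\E\,\cP_0-m_2\,\E\,\cP_2+O_*(T^{-\delta_0/2}).$$

Put $e_j=\E\,E_{\ell_j}(Z_j)$. By independence, the main term equals
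\begin{equation}\label{mainterm}
\E R\,\prod_{j=1}^Je_j\cdot\bigg(1-\frac{m_2}{\kappa^2}-\sum_{j=1}^J\frac{100\,\E\big(Z_j^2E_{\ell_j}(Z_j)\big)}{\ell_j^2e_j}\bigg).
\end{equation}
By \eqref{B} and \eqref{trunc}, we have $e_j\ge(1-2^{-\ell_j}B^2)\,\E\,e^{Z_j}$. Using \eqref{h} and Lemma \ref{lem-model}, we deduce that
$$e_j\ge\frac1{2B},\qquad\qquad\prod_{j=1}^Je_j\ge\frac12\prod_{p_0<p\le P}\E\,e^{-Y_p(X_p)}\gg1.$$
Moreover $w^2E_\ell(w)\le e^{3|w|}$, so $\E(Z_j^2E_{\ell_j}(Z_j))\le B$. By \eqref{h} and the choice of $\kappa$, the last factor in \eqref{mainterm} is at least $1-\frac14-\frac14$. Since $\E R\ge\frac14$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-mollifier}}

Take $\theta$ as in Lemma \ref{lem-average}. Then
$$\int M\,d\nu\ge\tfrac12e^{-C_3/\theta}\int\cP\,d\nu\gg1.$$
Suppose that $M(\sigma)\ne0$. Then the last factor of $\cP$ lies in $(0,1]$ at $\sigma$. Hence $|z|<\kappa$ and $|Z_j|<\ell_j/10$ for every $j$. By \eqref{trunc2} and \eqref{h},
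$$M(\sigma)\le e^{-C_3/\theta}R\,\exp\Big(\sum_{j=1}^JZ_j\Big).$$
Since $R$ is bounded on $\cF^*$ and $\sum_{j\le J}\ell_j\ll(\log\log T)^2$, this is at most $\exp((\log\log T)^3)$. If moreover $\sigma\in\cF$ and $T/2\le t_\sigma\le2T$, then Lemma \ref{lem-upper} and \eqref{R} give $\cL(\sigma)M(\sigma)\le1$. \qed

\begin{rem}\label{rem-sign}
In case (B), suppose that $K=\Q(\sqrt m)$ with $m>1$ square-free. Since $\chi$ is trivial on the principal idele $\sqrt m$, we have $\chi_\infty(1,-1)=\prod_{p\mid m}x_p(\chi)$. The polynomial $\frac12(1\pm\prod_{p\mid m}x_p)$ takes the values $0$ and $1$, each with probability $\frac12$ under $\prod\mu_p$. Multiplying $R$ by it therefore preserves \eqref{R}. Thus Theorem \ref{thm-toric} remains true if, on the left-hand side, we count only the characters with a prescribed value of $\chi_\infty(1,-1)$.
\end{rem}

\section{The twisted first moment}\label{sec-moment}

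Here we prove Theorem \ref{thm-moment}. We translate a fixed vector by $a(Q)$ and compare Parseval's identity with mixing, as in the work of Venkatesh \cite{Ven} and of Michel and Venkatesh \cite{MV}. Our test vectors are variants of those in \cite[Sections 3.6--3.7]{MV} and \cite{BJN}. We need an upper bound for the archimedean weights, but not their asymptotics, because the moment with $z^2$ already locates the mass of $\nu$.

In this section, $A$ and $d$ denote absolute constants which may change from line to line. Fix a real function $\beta\in C_c^\infty((-1,1))$ with $\int\beta^2=1$. In the induced and Whittaker models respectively, define
$$f[x]=\eta^{1/2}\beta(\eta x)e^{ix},\qquad W(y)=\eta^{-1/2}\beta\Big(\frac{\log y}\eta\Big)\quad(y>0),$$
with $W(y)=0$ for $y<0$. These are unit vectors, and $S_d(f),S_d(W)\ll_*\eta^{-A}$. We also have
\begin{equation}\label{approx}
\se W=iyW,\qquad\sff f=if+\eta f_1,\qquad\|(y-1)W\|\ll\eta,\qquad\|f_1\|\ll1,
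\end{equation}
where $f_1[x]=\eta^{1/2}\beta'(\eta x)e^{ix}$.

\subsection{Triple products}

Let $Q=\frac14+T^2$. For $w$ in the completed projective tensor product $\pi_\varphi\widehat\otimes\pi_\psi$, let $S_d(w)$ be the infimum of $\sum_kS_d(v_{1,k})S_d(v_{2,k})$ over all expansions $w=\sum_kv_{1,k}\otimes v_{2,k}$. By \eqref{sup}, the formula
$$F_w(g)=\sum_kv_{1,k}(g)\,v_{2,k}(ga(Q))$$
defines a smooth function on $\cX$ with bounded derivatives. By \eqref{conj}, we have $\cC F_w=F_{\cC_Qw}$, where
\begin{equation}\label{CQ}
\cC_Q=-Q\,\se\otimes\sff-Q^{-1}\,\sff\otimes\se-\tfrac12\,\sh\otimes\sh+\cC\otimes1+1\otimes\cC.
\end{equation}

\begin{lem}\label{lem-mixA}
Uniformly in $n$, we have
$$\langle A_nF_w,F_{w'}\rangle=\omega_\varphi(n)\omega_\psi(n)\langle w,w'\rangle+O_*\big(Q^{-1/5}S_d(w)S_d(w')\big).$$
\end{lem}

\begin{proof}
It is enough to treat $w=v_1\otimes v_2$ and $w'=v_1'\otimes v_2'$. The function $\Phi_i(g)=v_i(a(n)g)\overline{v_i'(g)}$ is defined on $\cX_n$, and its mean is $\langle A_nv_i,v_i'\rangle$. By \eqref{sup}, its derivatives up to the order needed in \eqref{mixing} are $O_*(S_d(v_i)S_d(v_i'))$, uniformly in $n$. Unfolding $A_n$, we find that
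$$\langle A_nF_w,F_{w'}\rangle=\int_{\cX_n}\Phi_1(g)\Phi_2(ga(Q))\,dg,$$
and we apply \eqref{mixing}.
\end{proof}

Through the induced model of $\pi_\psi$, a smooth function $x\mapsto w[x]\in\pi_\varphi$ supported in $|x|\le1/\eta$ defines an element of $\pi_\varphi\widehat\otimes\pi_\psi$. To see this, we expand it in a Fourier series on $[-2/\eta,2/\eta]$ and multiply by $\beta_1(\eta x)$, where $\beta_1\in C_c^\infty((-2,2))$ equals $1$ on $[-1,1]$. Integrating by parts $d+2$ times in the Fourier coefficients gives
\begin{equation}\label{proj}
S_d(w)\ll_*\eta^{-A}\max_{i\le d+2}\,\sup_x\,S_d\big(\partial_x^iw[x]\big).
\end{equation}

We take $W\in\pi_\varphi$ and $f\in\pi_\psi$ as above, and we define
$$w_0[x]=f[x]\cdot n'(-x/Q)W,\qquad\qquad w_2=\frac{(\cC_Q-Q)w_0}{\eta Q}.$$
Then $\|w_0\|=1$, and \eqref{proj} gives $S_d(w_0-W\otimes f)\ll_*\eta^{-A}Q^{-1}$. By \eqref{CQ} and \eqref{approx},
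$$w_2=\eta^{-1}(y-1)W\otimes f-i\,yW\otimes f_1+w_3,\qquad S_d(w_3)\ll_*\eta^{-A}Q^{-1}.$$
Hence $S_d(w_0),S_d(w_2)\ll_*\eta^{-A}$, and $\|w_2\|\ll1$ if $\delta_0$ is small enough.

Let $\nu$ be the spectral measure of $F_{w_0}$ on $\cF^*$. In particular, $\nu(\{u\})$ is the squared norm of the projection of $F_{w_0}$ to the closure of $\pi_u$. Let $z(\sigma)$ be the eigenvalue of $(\cC-Q)/(\eta Q)$ on $\sigma$, and let $m_k=\|w_k\|^2$ for $k\in\{0,2\}$.

\begin{proof}[Proof of Theorem \ref{thm-moment} in case (A)]
By Parseval's identity, Lemma \ref{lem-mixA}, and \eqref{modelA}, we have for $k\in\{0,2\}$
$$\int z^k\,\Omega_n(x)\,d\nu=\langle A_nF_{w_k},F_{w_k}\rangle=m_k\,\E\,\Omega_n(X)+O_*(\eta^{-A}Q^{-1/5}).$$
By \eqref{hecke}, the monomial $x^n$ is a linear combination of the $\Omega_m$ with $m\mid n$. The coefficients are non-negative, and their sum is $\prod_{p^j\|n}((p+1)/\sqrt p)^j\le n^2$. This proves (i), provided that $\delta_0$ is small enough.

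We next bound the archimedean weight. The tensor $(1\otimes a(Q))w_0$ is the function $x\mapsto Q^{1/2+it_\psi}f[Qx]\cdot n'(-x)W$. When we insert it in \eqref{ell}, the translation by $n'(-x)$ cancels the one in the argument of $W$. We get
$$I\big((1\otimes a(Q))w_0,v\big)=Q^{1/2+it_\psi}\int_\R f[Qx]\int_0^\infty W(y)y^{-1/2+it_\psi}\,\overline{W_v(a(y)n'(x))}\,d^\times y\,dx.$$
By the Cauchy--Schwarz inequality, the inner integral is $\ll\|n'(x)v\|=\|v\|$. Since $\int|f[x]|\,dx\ll\eta^{-1/2}$, we obtain
\begin{equation}\label{localA}
\big|I\big((1\otimes a(Q))w_0,v\big)\big|^2\ll\frac{\|v\|^2}{\eta Q},
\end{equation}
uniformly over all tempered principal series. Proposition \ref{ichino} extends to $\pi_\varphi\widehat\otimes\pi_\psi$ by continuity, so $\nu(\{u\})\ll\cL(u)/(\eta Q)$. Also
$$|t_u-T|\le\frac{|t_u^2-T^2|}T=\frac{\eta Q|z(u)|}T\le2\eta T|z(u)|.$$
Together with \eqref{weyl}, this proves (ii).

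On the constants and on the holomorphic forms we have $\eta z\le-1$. An Eisenstein series with $\eta|z|\le\frac12$ has parameter $t\in[T/2,2T]$. GRH implies the Lindel\"of bound for $L(\frac12+it,\varphi\times\psi)$, and $1/\zeta(1+2it)\ll\log T$. By Proposition \ref{ichino} and \eqref{localA}, these Eisenstein series have total mass $\ll_*T^{5/4}/(\eta Q)$. This proves (iii).
\end{proof}

\subsection{Toric periods}

Write $\tau(r)=e^{r\mathsf j}$ in $G$, with $\mathsf j=j_1\sff+j_2\sh+j_3\se$. We have $j_1\ne0$, since $K$ has no rational eigenvector. Composing the embedding of $K$ with the Galois conjugation changes the sign of $\mathsf j$, so we may assume that $j_1>0$. Let $Q=T/j_1$. For $v\in\pi_\varphi$, we define a function on $\cT$ and its Fourier coefficients by
$$F_v(t)=v(ta(Q)),\qquad\widehat F_v(\chi)=\int_\cT F_v(t)\overline{\chi(t)}\,dt.$$

\begin{lem}\label{lem-mixB}
There is an absolute $\delta_1>0$ such that, for every primitive ideal $\fa$ of norm $n$,
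$$\sum_\chi\chi(\fa)|\widehat F_v(\chi)|^2=\omega_\varphi(n)\|v\|^2+O_*\big(nQ^{-\delta_1}S_d(v)^2\big).$$
\end{lem}

\begin{proof}
Let $s$ be a finite idele which generates $\fa$. Since $\cO_K/\fa$ is cyclic of order $n$, we have $s\in\GL_2(\widehat\Z)a(n)\GL_2(\widehat\Z)$. The function $\Phi(g)=v(gs)\overline{v(g)}$ on $\PGL_2(\Q)\backslash\PGL_2(\A)$ therefore descends to a cover $\cX'$ of $\cX$ which is isomorphic to $\cX_n$. Its mean is $\langle A_nv,v\rangle=\omega_\varphi(n)\|v\|^2$. By \eqref{sup}, its derivatives of bounded order are $O_*(S_d(v)^2)$. By Parseval's identity, the sum in the lemma equals
\begin{equation}\label{orbit}
\int_{\bT(\Q)\backslash\bT(\A)}\Phi(ta(Q))\,dt,
\end{equation}
where $dt$ is the invariant probability measure.

We thicken the orbit, as in \cite{EM}. Let $\varepsilon>0$ be small, and let $k_\varepsilon(x)=\varepsilon^{-1}\beta(x/\varepsilon)^2$. For $t\in\bT(\A)$, consider
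$$\Phi_\varepsilon(t)=\iiint\Phi\big(t\,\tau(r)n(x)a(e^{x'})\,a(Q)\big)\,k_\varepsilon(r)k_\varepsilon(x)k_\varepsilon(x')\,dr\,dx\,dx'.$$
We have $n(x)a(e^{x'})a(Q)=a(Q)n(x/Q)a(e^{x'})$, and $dt$ is invariant under $\tau(r)$. Hence the integral of $\Phi_\varepsilon$ differs from \eqref{orbit} by $O_*(\varepsilon S_d(v)^2)$.

Since $j_1\ne0$, the map $(r,x,x')\mapsto\tau(r)n(x)a(e^{x'})$ is a diffeomorphism near the origin. The image of $t$ in $\cX$ lies in a fixed compact set, so $g\mapsto tg\in\cX'$ is injective on a neighborhood of the identity which does not depend on $t$ or $n$. It follows that
$$\Phi_\varepsilon(t)=\int_{\cX'}\Psi(g)\Phi(ga(Q))\,dg$$
for a smooth probability density $\Psi$. Let $\iota\le n^2$ be the degree of $\cX'$ over $\cX$. The derivatives of $\Psi$ of bounded order are $O_*(\iota\varepsilon^{-A})$, and its support has measure $O_*(1/\iota)$. Thus $S_d(\Psi)\ll_*n\varepsilon^{-A}$, and \eqref{mixing} gives
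$$\Phi_\varepsilon(t)=\omega_\varphi(n)\|v\|^2+O_*\big(n\varepsilon^{-A}Q^{-1/5}S_d(v)^2\big).$$
We conclude by taking $\varepsilon=Q^{-1/(5A+5)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-moment} in case (B)]
Take $f\in\pi_\varphi$ as above, and put
$$v_0=f,\qquad\qquad v_2=\frac{-i(T\sff+j_2\sh+j_3Q^{-1}\se)f-Tf}{\eta T}.$$
By \eqref{approx}, we have $S_d(v_2+if_1)\ll_*\eta^{-A}T^{-1}$. Hence $S_d(v_2)\ll_*\eta^{-A}$, and $\|v_2\|\ll1$ if $\delta_0$ is small enough. We define
$$\nu(\{\chi\})=|\widehat F_{v_0}(\chi)|^2,\qquad z(\chi)=\frac{t_\chi-T}{\eta T},\qquad m_k=\|v_k\|^2.$$
Differentiation along $\tau(r)$ multiplies $\widehat F_{v_0}(\chi)$ by $it_\chi$. By \eqref{conj}, this shows that $\widehat F_{v_2}(\chi)=z(\chi)\widehat F_{v_0}(\chi)$. For $k\in\{0,2\}$ and primitive $\fa$, Lemma \ref{lem-mixB} and \eqref{modelB} now give
$$\int z^k\chi(\fa)\,d\nu=m_k\,\E\,\xi(\fa)+O_*\big(N\fa\cdot\eta^{-A}Q^{-\delta_1}\big).$$
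The characters $\chi$ and $\xi$ are trivial on rational ideals. Hence $x^n$ is a sum of at most $n$ terms $\chi(\fa)$ with $\fa$ primitive and $N\fa\mid n$, and $X^n$ is the same sum with $\xi$ in place of $\chi$. This proves (i), provided that $\delta_0$ is small enough.

The unit vector $v=a(Q)f$ satisfies $v[x]=0$ for $|x|\geq1/(\eta Q)$. For small $r$, the matrix $\tau(r)$ is the product of an upper triangular matrix and $n'(j_1r+O_*(r^2))$. So $\widetilde v$ is a unit vector in $L^2(\bT(\R))$ whose support has measure at most $3/(\eta T)$. By the Cauchy--Schwarz inequality, the right-hand side of \eqref{localtoric} is at most $3/(\eta T)$. Proposition \ref{waldspurger} then gives
$$\nu(\{\chi\})\ll\frac{\cL(\chi)}{\eta\mathcal VT}.$$
Together with \eqref{weyl}, this proves (ii). Part (iii) is empty in this case.
\end{proof}

\subsection{Proof of Corollary \ref{cor-periods}}

We apply Theorems \ref{thm-triple} and \ref{thm-toric} with $H=T/2$.

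(a) We have $L(s,\varphi\times\varphi\times u)=L(s,\sym^2\varphi\times u)L(s,u)$, and $L(\frac12,u)=0$ for odd $u$. The forms counted in Theorem \ref{thm-triple} with $\psi=\varphi$ are therefore even. For even $u$, Watson's formula \cite[Theorem 3]{Wat} shows that $|\langle\varphi^2,u\rangle|^2$ is a positive multiple of $L(\frac12,\varphi\times\varphi\times u)$.

(b) Choose $g_0\in\PSL_2(\R)$ such that $g_0^{-1}\tau(r)g_0=a(e^r)$, and take $v=g_0\varphi$ in Proposition \ref{waldspurger}. Since the narrow class number is one, $\cT$ is a single circle, and $r\mapsto\tau(r)g_0i$ parametrizes $\gamma$. Up to a non-zero factor, the period of $v$ against $\chi$ is the $n$th Fourier coefficient of $\varphi$ along $\gamma$, where $t_\chi=2\pi n/\ell$.

We identify $\bT(\R)$ with $\R^\times$ by $y\mapsto g_0a(y)g_0^{-1}$. Then $\widetilde v(y)$ is a non-zero multiple of $\sgn(y)^{\epsilon_\varphi}(|y|/(y^2+y_1^2))^{1/2+it_\varphi}$ for some $y_1>0$. If $\chi_\infty(1,-1)=(-1)^{\epsilon_\varphi}$, the integral on the right of \eqref{localtoric} is a non-zero multiple of
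$$\Gamma\Big(\frac14+\frac{i(t_\varphi+t_\chi)}2\Big)\,\Gamma\Big(\frac14+\frac{i(t_\varphi-t_\chi)}2\Big).$$
For such $\chi$, the Fourier coefficient is thus non-zero whenever $\cL(\chi)\ne0$. We conclude by Remark \ref{rem-sign}.

(c) Again $\cT$ is a single circle. Choose $g_0\in\PSL_2(\R)$ such that $g_0^{-1}\bT(\R)g_0=\mathrm{PSO}(2)$, so that $g_0i$ is the CM point. Take $v=g_0a(e^\varrho)\varphi$ in Proposition \ref{waldspurger}. As $\varphi$ is a multiple of a real function, the period of $v$ against $\chi$ has absolute value $|\varphi_n(\varrho)|$, where $n=|t_\chi|/2$. The local integral is a positive multiple of the squared norm of the projection of $v$ to the $\chi_\infty$-eigenspace of $\bT(\R)$. This eigenspace is non-zero and $\varphi$ generates $\pi_\varphi$, so by the Cartan decomposition the projection is non-zero for some $\varrho$. Hence $\varphi_n\not\equiv0$ whenever $\cL(\chi)\ne0$. Finally, $\chi\mapsto t_\chi/2$ maps $\widehat\cT$ bijectively onto the multiples of $\frac12\#\cO_K^\times$, and the claim follows from Theorem \ref{thm-toric}. \qed

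\end{document}
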